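\documentclass[11pt]{amsart}
\usepackage{amssymb,amscd}

\newcommand\RE{\mathbb{R}}
\newcommand\ZA{\mathbb{Z}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\E{\mathcal E}
\newcommand\C{\mathcal C}
\newcommand\V{\mathcal V}
\newcommand\W{\mathcal W}
\newcommand\LL{\mathcal L}
\newcommand\HH{\mathcal H}
\newcommand\PP{\mathcal P}
\newcommand\m{\mathfrak m}
\newcommand\bH{\mathbf H}
\newcommand\bd{\mathbf d}
\newcommand\Str{\operatorname{Str}}
\newcommand\str{\operatorname{str}}
\newcommand\tr{\operatorname{tr}}
\newcommand\im{\operatorname{im}}
\newcommand\reg{\operatorname{reg}}
\newcommand\lin{\operatorname{lin}}
\newcommand\vol{\operatorname{vol}}
\newcommand\cd{\operatorname{cd}_\QQ}
\newcommand\holim{\operatorname*{holim}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

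\begin{document}

\title[Twisted torsion forms and $h$-cobordism spaces]
{Analytic torsion forms for twisted de Rham complexes and the rational
homotopy of $h$-cobordism spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach an analytic torsion form to a family of de Rham complexes twisted
by a flux with values in a differential graded algebra.
It is a regularized determinant, and it has no anomaly when the flux is
unimodular, whatever the dimension and the fundamental group of the fibers.
We prove a gluing formula and a Cheeger-M\"uller theorem: on a bundle of
$h$-cobordisms, the form computes a regulator of Waldhausen's parametrized
torsion.
For every compact manifold $X$ with fundamental group $\pi$, we deduce that
the twisted torsion and the linear invariant coming from $K_*(\ZA\pi)$ fit
into an exact sequence for the rational homotopy groups of the stable
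$h$-cobordism space of $X$.
They form a complete set of rational invariants in all positive degrees
$k\ge\cd\pi-1$.
In particular, a closed $3$-form gives non-zero torsion classes in every even
degree from $4$ on.
\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ be a compact connected smooth manifold with fundamental group $\pi$.
In high dimensions an $h$-cobordism on $X$ is classified by its Whitehead
torsion.
When $\pi$ is finite, this is determined up to finite order by Reidemeister
torsions \cite{Mil}, which have an analytic description \cite{RS,C,Mu}.
Wagoner \cite{Wag} proposed that families of manifolds should likewise be
detected by a higher analytic torsion.
Families of $h$-cobordisms are classified stably by a space $\HH(X)$, and
$\pi_k\HH(X)$ is the $(k-1)$-st homotopy group of the group of
pseudoisotopies of $X$ when $\dim X$ is large \cite{Ig1}.
Waldhausen expressed $\HH(X)$ through the algebraic $K$-theory $A(X)$
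\cite{Wa1,WJR}.
The higher torsions of flat bundles \cite{BL,Ig2,DWW} are modeled on the
linearization $A(X)\to K(\ZA\pi)$.
The rest of $A(X)$ is given rationally by the equivariant homology of the free
loop space \cite{Go1,Go2}, and it is often much larger.
If $X$ is a thickened wedge of two $3$-spheres, the linear part has rank at
most one in each degree, while the ranks of the rest grow exponentially.

Mathai and Wu \cite{MW} defined the analytic torsion of a de Rham differential
twisted by a flux form $H$, and asked about the corresponding torsion form of
a fibration.
On a single closed manifold of odd dimension, Mickler \cite{Mi1,Mi2} showed
that the twisted torsion reduces to the Ray-Singer torsion.
We show that in families the flux carries new information, and that this
information is the non-linear part of $A(X)$.

We let $H$ take values in a differential graded algebra, and define the torsion
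form as the regularized supertrace of $\log(1+KH)$, where $K$ is a contraction
of the untwisted complex with the same symbol as the Hodge contraction.
Since $K$ may be chosen with finite propagation, no assumption on $\pi$ is
needed.
We prove that the form is closed on bundles of $h$-cobordisms, that its class
$\tau$ is independent of the metric, and that it is additive under gluing.
We then prove that $\tau$ equals a regulator on $A(X)$
(Theorem~\ref{thm:cm}).
There is a universal flux on $X$, for which $\tau$ takes values in the homology
$\LL_*(X)$ of an explicit complex of cyclic words.
Our main result (Theorem~\ref{thm:main}) is the exact sequence
$$
\LL_{k+1}(B\pi)\longrightarrow\pi_k\HH(X)\otimes\QQ
\xrightarrow{(\lin,\,\tau)}\overline K_{k+1}(\pi)\oplus\LL_k(X)
\longrightarrow\LL_k(B\pi),\qquad k\ge1,
$$
where $\overline K_{k+1}(\pi)=(K_{k+1}(\ZA\pi)\otimes\QQ)/H_{k+1}(\pi;\QQ)$.
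The outer terms vanish once $k$ reaches the rational cohomological dimension
$\cd\pi$, and so for all $k\ge1$ if $\pi$ is finite.
Thus, in these degrees, every rational class with zero linearization is
detected by analytic torsion.
We add nothing to the study of the linear invariant.
Below degree $\cd\pi-1$ we obtain the exact sequence, but we claim injectivity
only when $X\to B\pi$ has a section.

The paper is organized as follows.
In \S1, we introduce algebra-valued fluxes and the universal flux.
In \S2, we construct the torsion form and compute its differential.
\S3 contains the product, gluing and stabilization formulas.
In \S4, we define the regulator and prove the Cheeger-M\"uller theorem.
In \S5, we calculate the regulator, prove the main result and give examples.

Several ideas come from earlier work.
Algebra-valued fluxes are the formal connections of Chen \cite{Ch}; their
relation to higher torsion is discussed by Igusa \cite{Ig3}.
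Lott \cite{Lo} defined torsion forms with coefficients in completed group
algebras, and Puchol and Yan \cite{PY} compare the analytic and topological
higher torsions of flat bundles.
The terms of $\log(1+KH)$ are one-loop integrals of the kind studied by
Axelrod and Singer \cite{AS}.
The closest topological work is that of Naef and Stoll \cite{NS}, who show by
rational homotopy theory that certain one-loop classes of fibrations vanish on
bundles of simply connected manifolds.
Our Theorem~\ref{thm:trans} is a vanishing theorem of the same kind at the
level of forms, and the torsion is the resulting secondary invariant.
The groups $\pi_k\HH(X)\otimes\QQ$ themselves are described by the theorems of
Waldhausen and Goodwillie, which we use.
What is new is their detection by analytic torsion.

\section{Twisted de Rham complexes in families}

In this section, we fix the notation and describe the universal flux.
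Commutators and traces are graded, and the Koszul sign rule is in force.

\subsection{Fluxes with values in an algebra}\label{sect:flux}
Let $\Gamma$ be a discrete group and $R_0=\RE\Gamma$.
A {\em coefficient algebra} is a graded algebra $R=R_0\oplus\m$ with a
differential $\partial$ of degree $-1$ that vanishes on $R_0$.
We require $\m$ to be complete for a filtration $\m=F^1\supset F^2\supset\cdots$
by differential ideals with $F^pF^q\subset F^{p+q}$.
The degrees in $\m$ may have either sign.
The product of an $i$-form and an element of degree $j$ has total degree $i-j$.

Tensor products with $R$ are inverse limits of algebraic tensor products with
$R/F^p$.
Modulo $F^p$, each family of forms or kernels below takes its values locally
in a finite dimensional space, and limits are understood in that sense.
All our formulas are compatible with a change of $p$.
We put $\m_\natural=\varprojlim\m/([R,\m]+F^p)$.

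Let $\widetilde M\to M$ be a $\Gamma$-covering of a manifold.
Then $\E=\widetilde M\times_\Gamma R$ is a flat bundle of right $R$-modules.
We write $\nabla$ for the sum of $\partial$ and the flat connection, on this
and on similar bundles.
A {\em flux} is a form $H$ of total degree $1$ with values in
$\widetilde M\times_\Gamma\m$, where $\Gamma$ acts by conjugation, such that
$$
\nabla H+H^2=0.
$$
The twisted de Rham complex is $(\Omega(M,\E),\nabla+H)$.
We fix a complete quotient complex $\LL$ of $\m_\natural$ in which
\begin{equation}\label{unimod}
\tr H=0,
\end{equation}
and we call $H$ {\em unimodular}.
The differential of $\LL$-valued forms is denoted by $\bd=d+\partial$, and
$\equiv$ means equality modulo the image of $\bd$.

For example, let $\Gamma$ be trivial, $R=\RE[u]$ with $u$ of degree $2$, and
$H=uH_3$ for a closed $3$-form $H_3$.
This is the complex of \cite{MW} with the powers of the flux recorded by $u$.
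Condition (\ref{unimod}) holds in the quotient $\LL=\m/\RE u$.

\subsection{The universal flux}\label{sect:univ}
For a simplicial set $Z$, let $V$ be its normalized rational chain complex,
with a $j$-simplex placed in degree $j-1$, and let
$\widehat T(V)=\prod_{p\ge0}V^{\otimes p}$.
Homotopy transfer from polynomial forms to Whitney forms gives a natural
unital $C_\infty$-structure on the cochains of a simplex \cite{CG}; see also
\cite{Ch,BFMT}.
In dual form, it consists of a differential $\partial$ on $\widehat T(V)$ and
a polynomial form $H$ on $Z$ with values in $\widehat T(V)$.
They satisfy $(d+\partial)H+H^2=0$, are natural in $Z$, and have the following
properties.
\begin{itemize}
\item[(U1)] $H$ and $\partial\sigma$, for each simplex $\sigma$, are Lie series.
Up to signs, their linear terms are $\sum w_\sigma\sigma$ and the boundary of
$\sigma$, where $w_\sigma$ is the Whitney form.
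\item[(U2)] If $Z$ has one vertex $a$ and no non-degenerate edge, then
$\partial a=-a^2$ and $\partial\sigma=-[a,\sigma]+\bar\partial\sigma$ for
$\sigma\ne a$, where $\bar\partial\sigma$ does not involve $a$.
\end{itemize}

Let $X$ be a simplicial set over $B\Gamma$, and take $Z=\widetilde X$.
By naturality, $H$ is a flux on $X$ with values in
$R(X)=\prod_pV^{\otimes p}\otimes\QQ\Gamma$, the completed crossed product.
Let $\W(X)=\m_\natural$ be its complex of cyclic words
$\sigma_1\cdots\sigma_p\,g$, with $p\ge1$ and $g\in\Gamma$.
By (U1), the words with $p=1$ and $g=1$ span a direct summand.
It is the chain complex of $X$ shifted down by one, and $\tr H$ takes values
in it.
Let $\LL(X)$ be the quotient by this summand, and $\LL_k(X)$ its homology.

\begin{lemma}\label{lem:words}
The functor $\W$ preserves weak equivalences, and $\W/F^{p+1}$ is $p$-excisive
in the sense of \cite{Go3}.
Moreover, $\LL_k(B\Gamma)=0$ for $k\ge\cd\Gamma$.
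\end{lemma}

\begin{proof}
The quotient $F^p\W/F^{p+1}\W$ is the space of coinvariants of a cyclic group
of order $p$ acting on $(V^{\otimes p}\otimes\QQ\Gamma)_\Gamma$.
Here $V$ is a bounded below complex of free $\QQ\Gamma$-modules, so the
quotient is homotopy invariant.
It is a summand of the diagonal of a functor that is excisive in each of $p$
variables, so it is $p$-excisive \cite[\S3]{Go3}.
For $X=B\Gamma$, its $k$-th homology is a summand of
$H_{k+p}(\Gamma;\QQ\Gamma)$, with the conjugation action.
The assertions follow because the filtration is complete.
\end{proof}

If $X$ is a compact connected manifold, we take $\Gamma=\pi_1X$ and apply the
construction to the nerve of a finite good cover.
A smooth partition of unity pulls polynomial forms on the nerve back to smooth
forms on $X$.
After extending scalars to $\RE$, we obtain the {\em universal flux} on $X$.
Extension of scalars is injective on $\LL_k(X)$, because $\QQ$ is a
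$\QQ$-linear retract of $\RE$.

\subsection{Fiber bundles and boundary conditions}\label{sect:fam}
Let $M\to B$ be a smooth bundle over a compact manifold.
The fibers are compact $n$-manifolds with corners, not necessarily orientable,
and each face is labeled {\em absolute} or {\em relative}.
Choose collars, and a vertical metric and a horizontal distribution that are
products on the collars.
Near a corner of codimension $l$, a fiber is then the quotient of a Riemannian
manifold by $l$ commuting reflections.
Let $\C(M)\subset\Omega(M,\E)$ consist of the forms that extend smoothly to
forms which are even across the absolute faces and odd across the relative
ones.

We require $H$ to be pulled back from each face near that face.
This is arranged by pulling back along a fiber-preserving map
$\kappa\colon M\to M$ that collapses smaller collars onto the faces.
The map $\kappa$ is homotopic to the identity through maps commuting with the
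reflections.
Hence, for the untwisted differential, $\kappa^*$ is a homotopy inverse to the
inclusion of $\C(M)$ in the complex of all forms that pull back to zero on the
relative faces.
We apply $\kappa^*$ to fluxes and chain maps without further mention.

A {\em finite complex} is a graded flat bundle $\V$ of finitely generated free
$R_0$-modules over $B$, with a differential $\nabla+\omega$ on
$\Omega(B,\V\otimes_{R_0}R)$, where $\omega$ is a form with coefficients
in $\m$.
Let $f$ be an $\Omega(B)\otimes R$-linear chain map from it to $\C(M)$.
We write the differential of the mapping cone of $f$ as
$$
D+\bH.
$$
Here $D$ is the differential of the cone of the reduction of $f$ modulo $\m$,
with no fluxes, and $\bH$ has coefficients in $\m$.
Thus $D^2=0$ and $[D,\bH]+\bH^2=0$.
The operator $\bH-H$ is smoothing along the fibers, with supertrace
$-\str\omega$.

We call $f$ a {\em model} if $[D,h]=1$ for some $\Omega(B)$-linear operator
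$h$ that is continuous on smooth forms and has coefficients in $R_0$.
The last condition means finite propagation on $\widetilde M$.
It is enough to contract the fiber differential, locally and smoothly
over $B$.
Indeed, a partition of unity then gives $h$ with $[D,h]-1$ nilpotent, and
$h[D,h]^{-1}$ is a contraction.
If $\V=0$ is a model, we call $M$ {\em acyclic}.

The main example is an {\em $h$-cobordism bundle} on a compact manifold $X$.
This is a codimension zero subbundle $W\subset B\times X\times[0,1]$, equal to
$B\times X\times[0,\frac12]$ near $\partial X$, whose fibers are
$h$-cobordisms on $X\times\{0\}$.
The bottom face is relative, the other faces are absolute, and the flux is
pulled back from $X$.
A fiberwise deformation retraction onto the bottom shows that $W$ is acyclic.

\section{Analytic torsion forms of twisted de Rham complexes}

In this section, we define the torsion form.
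The operators involved are not of trace class.
We first show that their supertraces behave as if they were, by counting
interior multiplications as in the local index theorem (cf.~\cite{BGV}).

\subsection{The regularized supertrace}
Let $z^1,\dots,z^n$ be fiber coordinates, $e^i$ exterior multiplication by
$dz^i$, and $\iota_i$ the dual interior multiplication.
We consider $\Omega(B)\otimes R$-linear families of pseudodifferential
operators along the fibers, with symbols of type $(1,0)$, that commute with
the local reflections.
Let $\Psi^s$ consist of those which are locally of the form
$$
\sum_{I,J}e^I\iota_J\,Q_{IJ},\qquad\operatorname{ord}Q_{IJ}\le s-|J|,
$$
where $Q_{IJ}$ acts on functions and has coefficients in $\Omega(B)\otimes R$.
This does not depend on the coordinates, and
$\Psi^s\Psi^{s'}\subset\Psi^{s+s'}$.
We use the symbol topology, including all derivatives along $B$.
Operators to or from a finite complex are required to be smoothing.

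Call $Q$ {\em scalar} if, in flat trivializations of $\E$, it has coefficients
in $\Omega(B)$ alone.
A commutator with multiplication by a form $\alpha$ either removes a factor
$\iota_i$ or lowers the order of $Q_{IJ}$.
Therefore
\begin{equation}\label{comm}
[\alpha,Q]\in\Psi^{s-1}\quad\text{for scalar }Q\in\Psi^s,
\end{equation}
continuously in $Q$, even if $\alpha$ has values in an algebra.

For a smoothing operator $Q$, let $\Str Q\in\Omega(B)\otimes\LL$ be the
fiberwise supertrace, with its $R_0$-component discarded.
It vanishes on commutators, and Stokes' theorem gives $\bd\Str Q=\Str[D,Q]$.

\begin{lemma}\label{lem:str}
The supertrace extends continuously to $\Psi^{-1/2}$.
\end{lemma}

\begin{proof}
We may assume that $Q$ is supported in a chart.
Its trace on forms of the prescribed parities is an average, with signs, of
the traces of $\rho^*Q$, where $\rho$ runs over the products of reflections.
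Suppose $\rho$ reverses $l\ge0$ coordinates $z''$ and fixes the others, $z'$.
The supertrace of $\rho^*e^I\iota_J$ on the exterior algebra vanishes unless
$J$ contains all $n-l$ fixed directions.
The remaining terms are multiples of
$$
\iint e^{-2iz''\cdot\zeta''}q(z,\zeta)\,dz\,d\zeta,
\qquad\operatorname{ord}q\le-\tfrac12-(n-l).
$$
Integration by parts in $z''$ gives arbitrary decay in $\zeta''$, and the
integral over $\zeta'\in\RE^{n-l}$ converges absolutely.
\end{proof}

Let $d_M$ be the exterior derivative of the total space, with real
coefficients, and $\delta$ the codifferential along the fibers.
Then $L=[d_M,\delta]$ is $\Omega(B)$-linear and commutes with $d_M$ and
$\delta$.
It differs from the fiberwise Hodge Laplacian by a first order operator of
positive degree on $B$.
Consider the operators
$$
\delta\int_0^1e^{-tL}\,dt\qquad\text{and}\qquad e^{-tL}.
$$
Multiply their kernels by a cut-off function equal to $1$ near the diagonal
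and of small support, and let them act on $\E$ by parallel transport.
We denote the resulting scalar operators by $K_0$ and $J_t$.
On a finite complex we put $K_0=0$ and $J_t=1$.

\begin{lemma}\label{lem:heat}
We have $K_0\in\Psi^0$, and $K_0^2$ and $1-[D,K_0]$ are smoothing.
As $t\to0$, $J_t\to1$ in $\Psi^{1/2}$, while $[D,J_t]$ and $[K_0,J_t]$ tend to
zero as smooth kernels.
\end{lemma}

\begin{proof}
A differential operator lies in $\Psi^s$ if it has degree at most $s$ in the
operators $\partial/\partial z^i$ and $\iota_i$ together.
The commutator of two scalar differential operators of degrees $s$ and $s'$
has degree at most $s+s'-1$.
Now $\delta$ has degree $2$, and $d_M$ is locally the sum of the exterior
derivative of $B$ and an operator of degree $1$.
Hence $L\in\Psi^2$, and its leading symbol is $|\zeta|^2$.

By induction in the usual recursion for the symbol of the resolvent of $L$
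\cite{Gi}, the term of order $-2-j$ contains at most $j$ factors $\iota_i$.
There are never more than $n$ such factors, so a remainder of order $-2-n$
needs no further estimate.
It follows that the parametrix $\int_0^1e^{-tL}dt$ lies in $\Psi^{-2}$, and
that $e^{-tL}$ is bounded in $\Psi^0$ for $0<t\le1$.
Since $e^{-tL}\to1$ on smooth forms, it converges in $\Psi^{1/2}$.

Before the cut-off, the first operator has square zero, commutes with
$e^{-tL}$, and has commutator $1-e^{-L}$ with $d_M$.
The cut-off changes it by a smoothing operator, and changes $e^{-tL}$ by a
smooth kernel that is $O(t^\infty)$.
Finally, $[S,J_t]\to0$ for every smoothing $S$.
\end{proof}

\begin{lemma}\label{lem:trace}
Put $\Str_tQ=\Str(QJ_t)$.
The following hold, with limits in the smooth topology as $t\to0$.
\begin{itemize}
\item[(a)] If $Q\in\Psi^{-1}$, then $\Str_tQ\to\Str Q$, and $\Str[P,Q]=0$ for
all $P\in\Psi^0$.
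\item[(b)] If $Q\in\Psi^0$, and $P$ equals $K_0$ or $H$ up to a smoothing
operator, then $\Str_t[P,Q]\to0$.
\item[(c)] If $Q\in\Psi^0$, then $\bd\Str_tQ-\Str_t[D,Q]\to0$.
\item[(d)] $\Str_tH=\Str_t(K_0H)=0$.
\end{itemize}
\end{lemma}

\begin{proof}
Since $QJ_t$ is smoothing, $\Str_t[P,Q]=\pm\Str(Q[P,J_t])$, and the expression
in (c) is $\pm\Str(Q[D,J_t])$.
In (a), $J_t-1$ and $[P,J_t]$ tend to zero in $\Psi^{1/2}$.
In (b), $[P,J_t]\to0$ in $\Psi^{-1/2}$, by Lemma~\ref{lem:heat} and
(\ref{comm}).
So (a), (b) and (c) follow from Lemma~\ref{lem:str}.
The operators $K_0$ and $J_t$ are scalar and supported near the diagonal.
The traces in (d) therefore depend on $H$ only through $\tr H$, which is zero.
\end{proof}

\subsection{The construction of the torsion form}
Let $f$ be a model, with contraction $h$.
Then $K=K_0+h(1-[D,K_0])$ has coefficients in $R_0$ and satisfies
\begin{equation}\label{K}
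[D,K]=1,\qquad K-K_0\text{ is smoothing}.
\end{equation}
For any such $K$, we define the {\em analytic torsion form} by
\begin{equation}\label{def}
T(M,f)=\lim_{t\to0}\Str_t\log(1+K\bH)\in\Omega(B)\otimes\LL.
\end{equation}
The logarithm is a finite sum modulo each $F^p$.
When $M$ is acyclic we write $T(M)$.

To see the relation with \cite{MW}, suppose that $\Gamma$ is trivial and $M$
is acyclic.
We can then take $K=\delta L^{-1}$.
The operator $1+KH$ is the identity modulo $\im\delta$, and on $\im\delta$ it
is $(\delta d_M)^{-1}\delta(d_M+H)$.
Thus (\ref{def}) compares a twisted partial Laplacian with the untwisted one.

\begin{theorem}[transgression formula]\label{thm:trans}
The limit (\ref{def}) exists, and
$$
\bd\,T(M,f)=-\str\omega.
$$
In particular, $T(M)$ is closed if $M$ is acyclic.
\end{theorem}

\begin{proof}
By (\ref{comm}) and Lemma~\ref{lem:heat},
\begin{equation}\label{KHK}
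K\bH K=K[\bH,K]-K^2\bH\in\Psi^{-1}.
\end{equation}
So $\Str_t(K\bH)^p$ converges for $p\ge2$.
It converges for $p=1$ by Lemma~\ref{lem:trace}(d), as $K\bH-K_0H$ is
smoothing.

Put $g=1+K\bH$.
Then $[D,g]=\bH+K\bH^2=g\bH$.
By Lemma~\ref{lem:trace}(b), a word in $K$ and $\bH$ can be permuted
cyclically under $\Str_t$, with an error that tends to zero.
Together with (c), this gives
$$
\bd\Str_t\log g=\Str_t(g^{-1}[D,g])+o(1)=\Str_t\bH+o(1).
$$
By (d), the right hand side tends to $\Str(\bH-H)=-\str\omega$.
\end{proof}

We shall use the operator $Z=\bH g^{-1}$.
From $[D,g]=g\bH$ and $[D,\bH]=-\bH^2$ we get
\begin{equation}\label{Z}
[D,Z]=0.
\end{equation}

\begin{corollary}\label{cor:indep}
Modulo exact forms, $T(M,f)$ is independent of $K$, the metric, the horizontal
distribution, the collars and $\kappa$.
For an acyclic bundle with flux pulled back along a map $M\to X$, it depends
only on the homotopy class of that map.
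\end{corollary}

\begin{proof}
Let $K$ move along a line segment of operators satisfying (\ref{K}).
Then $\dot K$ is smoothing and equals $[D,K\dot K]$.
By (\ref{Z}), $\dot T=\Str(\dot KZ)=\bd\Str(K\dot KZ)$.
Any two choices of the other data are joined by a family over
$B\times[0,1]$ whose finite complex is pulled back from $B$.
Apply Theorem~\ref{thm:trans} to this family and integrate over $[0,1]$.
\end{proof}

For an acyclic bundle $M$ over $S^k$, $k\ge1$, we set
$$
\tau(M)=\Big[\int_{S^k}T(M)\Big]\in H_k(\LL).
$$
It is unchanged in families over $S^k\times[0,1]$.
It vanishes if the bundle is a product and the flux is pulled back from the
fiber, for then $T(M)$ can be taken to have degree zero on the base.

\section{Functorial properties of the torsion forms}

In this section, we prove product and gluing formulas.
We deduce that $\tau$ is defined on the stable $h$-cobordism space.

\begin{proposition}\label{prop:prod}
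Let $N$ be a compact manifold with corners and labeled faces, and give
$M\times N$ the flux pulled back from $M$.
If the real cohomology of $N$ modulo its relative faces is zero, then
$M\times N$ is acyclic and $T(M\times N)\equiv0$.
If $N$ is an interval with absolute ends and $M$ is acyclic, then
$T(M\times N)\equiv T(M)$.
\end{proposition}

\begin{proof}
Use a product metric, and a cut-off function that involves only the variables
of $M$; this does not affect (\ref{K}) or the limit (\ref{def}).
Then $K_0$, $J_t$ and $H$ commute, in the graded sense, with $\delta_N$ and
with the Laplacian $\Delta_N$.
Split the forms on $N$ into harmonic forms and their complement.
Choose $h=\delta_N\Delta_N^{-1}$ on the complement.
There $J_t\log(1+KH)$ is smoothing and commutes with $\delta_N$.
Since $1=[d_N\Delta_N^{-1},\delta_N]$, it is a commutator and has supertrace
zero.
The harmonic part is zero in the first case and is $\C(M)$ in the second.
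\end{proof}

Suppose that a hypersurface subbundle $Y$, transverse to the faces and
corners, divides $M$ into $M_1$ and $M_2$.
We make $Y$ an absolute face of $M_1$ and a relative face of $M_2$, and write
$(M_2,Y)$ for the latter.

\begin{theorem}[gluing formula]\label{thm:glue}
Suppose $M_1$ is acyclic and $f$ is a model for $(M_2,Y)$ that vanishes
near $Y$.
Then its extension by zero is a model for $M$, and
$$
T(M,f)\equiv T(M_1)+T((M_2,Y),f).
$$
\end{theorem}

\begin{proof}
We use the deformation of transmission conditions due to Vishik \cite{Vi},
in the gauge-theoretic form of Lesch \cite{Le}.
Fold a two-sided collar of $Y$ on which all data are of product type and
$f=0$.
A form on $M_1\sqcup M_2$ is there a pair $(\alpha_1,\alpha_2)$ of forms on
$Y\times[0,1)$.
For $0\le\lambda\le1$, define a cone $\C_\lambda$ by requiring that
$\alpha_1+\lambda\alpha_2$ be even and $\alpha_2-\lambda\alpha_1$ odd
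across $Y$.
Then $\C_1$ is the cone for $M$, and $\C_0$ is the direct sum of the two
complexes on the right hand side.

Collapsing part of the collar gives a homotopy equivalence from $\C_\lambda$
to its subcomplex of forms that are pulled back from $Y$ near $Y$.
Extend $\lambda\alpha_1|_Y$ to $M_2$ with a cut-off function.
This splits the subcomplex into the corresponding complexes of $M_1$ and
$(M_2,Y)$, with a triangular differential that is affine in $\lambda$.
Hence $\C_\lambda$ has a contraction that is smooth in $\lambda\in[0,1]$.
Near $Y$, $\C_\lambda$ is the sum of an absolute and a relative complex.
So the constructions of \S2 apply to it and give forms $T_\lambda$.

Let $O$ be a rotation of $(\alpha_1,\alpha_2)$ depending on the collar
coordinate, through the angle $\arctan\lambda$ near $Y$ and through zero near
the other end.
Extend it by the identity.
It commutes with $\bH$ and maps $\C_0$ onto $\C_\lambda$.
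We conjugate all operators by $O$, so that they act on $\C_0$.
On the collar, the classes $\Psi^s$ now consist of $2\times2$ matrices whose
off-diagonal entries are smoothing near both ends.
A dot denotes the derivative in $\lambda$.
Then $\dot D$ is a matrix of $1$-forms supported inside the collar.
Modulo smoothing operators, $K=O^{-1}K_0O$ inside the collar, and $K$ is
constant in $\lambda$ elsewhere.
As in (\ref{comm}) and (\ref{KHK}), it follows that $\dot K$ and $K\dot DK$
lie in $\Psi^{-1}$.

Differentiating $D^2=0$ and $[D,K]=1$ shows that $P=\dot K+K\dot DK$ commutes
with $D$.
So $P=[D,KP]$.
By Lemma~\ref{lem:trace} and (\ref{Z}),
\begin{equation}\label{var}
\dot T_\lambda=\Str(\dot KZ)=\bd\Str(KPZ)+\Str(\dot D\,KZK).
\end{equation}

Let $\Pi$ be the projection onto the forms on $M_2$ and the finite complex.
For $\lambda>0$, put
$$
\xi=O^{-1}\dot O-\lambda^{-1}O^{-1}\Pi O.
$$
Then $\xi$ commutes with $\bH$, and $\dot D=[D,\xi]$ as a differential
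expression.
Near $Y$, the matrix $\xi$ is constant, and its entry from the absolute to the
relative component is $(1+\lambda^2)^{-1}-(1+\lambda^2)^{-1}=0$.
Let $Q$ be smoothing.
The kernel of $\xi Q$, restricted to the diagonal, is a form on
$M_1\sqcup M_2$ that pulls back to zero on both copies of $Y$.
On $M_1$ this is the boundary condition in the second variable, and on $M_2$
it follows from the vanishing of that entry.
So Stokes' theorem gives
\begin{equation}\label{stokes}
\bd\Str(\xi Q)=\Str(\dot DQ)+\Str(\xi[D,Q]).
\end{equation}
The functional $Q\mapsto\Str(\xi Q)$ is continuous on $\Psi^{-1/2}$, because
near $Y$ the off-diagonal entry of $\xi$ meets only a smoothing entry of $Q$.

Take $Q=KZKJ_t$ in (\ref{stokes}).
We have $KZK=g^{-1}K\bH K\in\Psi^{-1}$ and
$$
[D,KZK]=ZK+KZ=[\bH,g^{-1}K].
$$
Since $\xi$ commutes with $\bH$, the last term of (\ref{stokes}) is
$\pm\Str(\xi g^{-1}K[\bH,J_t])+o(1)$, which tends to zero.
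Thus (\ref{var}) becomes
$$
\dot T_\lambda=\bd\gamma_\lambda,\qquad
\gamma_\lambda=\Str(KPZ)+\Str(\xi KZK).
$$
Both $T_\lambda$ and $\lambda\gamma_\lambda$ are smooth on $[0,1]$.
The value $\gamma'$ of $\lambda\gamma_\lambda$ at zero is therefore closed, and
$T_1-T_0=\bd\int_0^1(\gamma_\lambda-\lambda^{-1}\gamma')\,d\lambda$.
\end{proof}

\begin{corollary}\label{cor:round}
For an acyclic bundle, rounding the corner between two absolute faces does not
change the torsion form modulo exact forms.
\end{corollary}

\begin{proof}
Let $C$ be the corner.
It has a neighborhood $C\times N$, where $N$ is a quarter disc before rounding
and a half disc after rounding.
The complements of these neighborhoods are isomorphic acyclic bundles.
In both cases the cohomology of $N$ modulo its circular arc is zero.
Apply Theorem~\ref{thm:glue} and Proposition~\ref{prop:prod}.
\end{proof}

Let $J$ be an interval.
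An $h$-cobordism bundle $W$ on $X$ has two stabilizations on $X\times J$
\cite{Wa1}.
Up to isomorphism and rounding of corners, the lower one $\underline\sigma W$
is $W\times J$.
The upper one $\overline\sigma W$ is obtained by attaching to each end of
$W\times J$ the product of $X\times[0,1]$ with an interval, along
$W\subset X\times[0,1]$.
The space $\HH(X)$ is the colimit of the classifying spaces of $h$-cobordism
bundles under $\underline\sigma$.

\begin{proposition}\label{prop:stab}
For $W$ over $S^k$, we have $\tau(\underline\sigma W)=\tau(W)$ and
$\tau(\overline\sigma W)=-\tau(W)$.
In particular, $\tau$ is defined on $\pi_k\HH(X)$.
\end{proposition}

\begin{proof}
The first formula follows from Proposition~\ref{prop:prod} and
Corollary~\ref{cor:round}.
For the second, cut $\overline\sigma W$ along the copy $Y$ of $W$ over the
midpoint of $J$.
Each half $M_i$ is a product bundle with an external collar attached along
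$W$.
After rounding it is again a product bundle, so $\tau(M_i)=0$ when $Y$ is
absolute.
Cutting $M_2$ along a parallel copy of $Y$ gives
$0=\tau(W\times J)+\tau(M_2,Y)$.
Hence $\tau(\overline\sigma W)=\tau(M_1)+\tau(M_2,Y)=-\tau(W)$.
\end{proof}

\section{The regulator and a Cheeger-M\"uller theorem}

In this section, we define the topological counterpart of the torsion form and
prove that the two agree.
We regard $A(X)$ as a connective spectrum, and chain complexes as
Eilenberg-MacLane spectra.

\subsection{The regulator of a flux}\label{sect:reg}
Let $X$ be a connected simplicial set with a flux $H$, not necessarily
unimodular.
Forms on a simplicial set are compatible families of forms on its simplices,
either smooth, or polynomial over $\QQ$.
An {\em $m$-spherical family} over a simplicial set $S$ is a simplicial set
$E$ that contains $S\times X$ as a retract.
We require each homotopy fiber $E_s$ to be equivalent, as a retractive space
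over $X$, to the wedge of $X$ with finitely many $m$-spheres.

The groups $\V_s=H^m(E_s,X;\E/\E\m)$ form a local system of free
$R_0$-modules on $S$.
The relative chains of $(E_s,X)$ on the $\Gamma$-covering are equivalent to a
finitely generated free module in degree $m$.
Hence the identity of $\V$ determines a Thom class, and multiplication by it
is a Thom isomorphism for any coefficients.
A {\em Thom model} consists of a flux $\omega$ on $\V\otimes_{R_0}R$ and a
form $f$ of total degree $m$ on $E$, with values in
$\operatorname{Hom}_R(\V\otimes_{R_0}R,\E)$.
We require that $f$ vanish on $S\times X$, that its reduction $f_0$ modulo
$\m$ represent the Thom class, and that
\begin{equation}\label{thom}
\nabla\omega+\omega^2=0,\qquad\nabla f+Hf-(-1)^mf\omega=0.
\end{equation}

\begin{lemma}\label{lem:thom}
A Thom model over a subcomplex of $S$ extends to $S$.
The same holds for smooth forms on a compact smooth family, and a compact
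submanifold of its base.
\end{lemma}

\begin{proof}
Restriction of forms is surjective.
So we can extend $\omega$ and $f$ in such a way that $f_0$ is closed and
represents the Thom class.
Suppose the left hand sides $\Theta$ and $e$ of (\ref{thom}) vanish modulo
$F^p$.
The Bianchi identities give $\nabla\Theta=0$ and $\nabla e=-f_0\Theta$ modulo
$F^{p+1}$.
Thus $(\Theta,e)$ is a cocycle in the cone of multiplication by $f_0$, taken
relative to the subcomplex and with coefficients in $F^p/F^{p+1}$.
This cone is acyclic by the Thom isomorphism.
Subtracting a primitive from $(\omega,f)$ solves (\ref{thom}) modulo
$F^{p+1}$.
We conclude by induction and completeness.
\end{proof}

Consider the nerve of the category of $m$-spherical retractive spaces over $X$
and their weak equivalences.
It is $\coprod_rBG^m_r$, where $G^m_r$ is the monoid of self-equivalences of
$X\vee\bigvee^rS^m$ as a retractive space.
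By \cite[\S2.2]{Wa2}, $A(X)$ is the colimit under suspension of the group
completions of these nerves with respect to wedge sum.
Each nerve carries a tautological family, the homotopy colimit.
By Lemma~\ref{lem:thom}, its homotopy type is unchanged if we equip every
simplex with a Thom model.

Thom models can be added under wedge sum.
They can be suspended, by replacing $f$ with $ds\wedge f$, where $s$ is the
suspension coordinate.
They can be pushed forward along maps $X\to X'$ and $R\to R'$ that match the
fluxes, by extending $f$ by zero.
The closed form $\tr\omega$ is additive for the first operation, unchanged by
the second and natural for the third.
The closed $\m_\natural$-valued forms of total degree $1$ on simplices make up
a simplicial abelian group with homotopy groups $H_{*-1}(\m_\natural)$.
So $\tr\omega$ defines a natural map of spectra, the {\em regulator}
$$
\reg\colon A(X)\to\Sigma\m_\natural,\qquad
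\reg\colon\pi_{k+1}A(X)\to H_k(\m_\natural).
$$

The unit $\Sigma^\infty X_+\to A(X)$ comes from the family
$x\mapsto X\sqcup\{x\}$ over $X$.
This family has the Thom model
\begin{equation}\label{unit}
\omega=H,\qquad f=1.
\end{equation}

\subsection{Comparison with the analytic torsion}
Let $X$ be a compact connected manifold.
We recall Waldhausen's theorem in its geometric form
(\cite[\S\S1, 5]{Wa1}, \cite{WJR}; see also \cite{BDW}).
Let $\PP^m_r(X\times J^l)$ be his space of partitions.
It classifies families of codimension zero submanifolds
$M\subset X\times J^l\times[0,1]$ that contain the bottom, are standard near
the sides, and are related by $h$-cobordisms to a collar with $r$ trivial
$m$-handles.
Such a family is $m$-spherical over $X\times J^l$.
Let $\PP$ be the colimit over $l$, $m$ and $r$, where $m$ is raised by the
upper stabilization.
The corresponding colimit of $h$-cobordism spaces is equivalent to its stage
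$m=0$, which is $\HH(X)$.
The theorem gives a homotopy fiber sequence
\begin{equation}\label{wald}
\HH(X)\longrightarrow\PP^+\longrightarrow
\big(\operatorname{colim}BG^m_r\big)^+=\Omega^\infty_0A(X).
\end{equation}
The first map attaches trivial handles near the sides, and the second forgets
the manifold structure.
The null-homotopy of the composite collapses the $h$-cobordism onto its bottom.
The connecting map
$$
\beta\colon\pi_{k+1}A(X)\to\pi_k\HH(X)
$$
is surjective, and its kernel is the image of the unit, which is split
injective.

\begin{theorem}[Cheeger-M\"uller theorem for twisted torsion forms]
\label{thm:cm}
Let $H$ be a unimodular flux on a compact connected manifold $X$, and let
$k\ge1$.
For every $x\in\pi_{k+1}A(X)$,
$$
\tau(\beta x)=\pm\reg(x)\quad\text{in }H_k(\LL),
$$
with a sign that depends only on the orientation conventions.
\end{theorem}

\begin{proof}
Lift $x$ to a map $(D^{k+1},S^k)\to(\PP^+,\HH(X))$.
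The plus construction preserves homology, and homology commutes with the
colimits.
So the disc is homologous, relative to its boundary, to a chain in one of the
spaces $\PP^m_r(X\times J^l)$.
Thicken a finite complex that carries this chain.
We obtain a compact manifold $B\supset S^k$, a smooth chain $b$ in $B$ with
boundary $S^k$, and a family of partitions $M\to B$.
Over $S^k$, $M$ is an $h$-cobordism bundle $W$ with trivial handles attached,
and $W$ represents $\beta x$ at stage $m$.
By Proposition~\ref{prop:stab},
\begin{equation}\label{stage}
\tau(\beta x)=(-1)^m\tau(W).
\end{equation}

Over $S^k$, cut $M$ along a constant hypersurface $Y$ into a part $M_1$
isomorphic to $W$ and a constant part $M_2$ that contains the handles.
Choose a constant Thom model on $M_2$ that vanishes near $Y$, and extend it by
zero over $M_1$.
By Lemma~\ref{lem:thom}, it extends to a smooth Thom model $(\omega,f)$
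over $B$.
Over $S^k$ it is pulled back from a point by the trivialization that gives the
null-homotopy in (\ref{wald}).
It therefore descends, on smooth singular simplices, to the spherical family
over $B/S^k$.
The cycle $b$ in $B/S^k$ maps to the Hurewicz image of $x$, so
\begin{equation}\label{regx}
\reg(x)=\Big[\int_b\tr\omega\Big].
\end{equation}

Place $\V$ in degree $m$.
By (\ref{thom}), $f$ is a chain map from a finite complex to $\C(M)$, and the
flux of that complex has supertrace $(-1)^m\tr\omega$.
This chain map is a model in the sense of \S\ref{sect:fam}.
Indeed, over a ball in $B$ the family is trivial, and $f_0$ is cohomologous to
a constant Thom form.
The fiber is homotopy equivalent, relative to its bottom, to a collar with
$m$-handles.
For the latter, the Poincar\'e lemma on the handles provides a continuous
contraction of the cone with coefficients in $R_0$.

Theorem~\ref{thm:trans} and Stokes' theorem now give
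$$
\Big[\int_{S^k}T(M,f)\Big]=-(-1)^m\Big[\int_b\tr\omega\Big].
$$
By Theorem~\ref{thm:glue}, the left hand side is $\tau(W)$, since the constant
part contributes only in degree zero.
The result follows from (\ref{stage}) and (\ref{regx}).
\end{proof}

\section{Calculations and the rational homotopy of $h$-cobordism spaces}

In this section, we calculate the regulator of the universal flux, first on
wedges of spheres and then in general.
The coefficients are rational.
For a space $X$ over $B\Gamma$, let $\widetilde A(X)$ be the rationalized
homotopy fiber of $A(X)\to A(B\Gamma)$, and let $\widetilde\W(X)$ be the
homotopy fiber of $\W(X)\to\W(B\Gamma)$.

We use two theorems of Goodwillie.
\begin{itemize}
\item[(G1)] If $X\to B\Gamma$ is $2$-connected, then $\widetilde A(X)$ is
naturally equivalent to the suspension of the relative cyclic homology of
$C_*(\Omega X;\QQ)\to\QQ\Gamma$.
Under this equivalence, the Dennis trace is Connes' operator \cite{Go2}.
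\item[(G2)] The functor $A$ is $1$-analytic \cite[\S4]{Go3}.
In particular, it takes a strongly cocartesian $N$-cube of $2$-connected maps
to a cube that is $(N+c)$-cartesian, for a constant $c$.
\end{itemize}

\subsection{Wedges of spheres}
Let $X=B\Gamma\vee\bigvee_iS^j$, where $j\ge2$ and the index set is arbitrary.
The algebra $C_*(\Omega X;\QQ)$ is equivalent to the free product
$\Lambda=\QQ\Gamma\langle n_i\rangle$, with $n_i$ of degree $j-1$ and zero
differential.
Let $\mathfrak n$ be the ideal generated by the $n_i$.
Then $H=\sum_i\vol_i\,n_i$ is a flux with values in $\Lambda$, where $\vol_i$
is a $j$-form of integral $1$ on the $i$-th sphere.

\begin{lemma}\label{lem:wedge}
The regulator of this flux is an equivalence
$\widetilde A(X)\to\Sigma\mathfrak n_\natural$.
\end{lemma}

\begin{proof}
The algebra $\Lambda$ is the tensor algebra of a free $\QQ\Gamma$-bimodule.
So its relative cyclic homology is $\mathfrak n_\natural$, and Connes' operator
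is injective on it, as it is on any part of positive weight \cite{Go1}.
For $1\le k\ll m$ we have $\pi_kG^m_1\otimes\QQ=H_k(\Omega X;\QQ)=\Lambda_k$.
An element $w\in\Lambda_k$ thus gives a class
$\langle w\rangle\in\pi_{k+1}\widetilde A(X)$, that of the family over
$S^{k+1}$ with clutching map $1+w$.
Its Dennis trace is $\pm1\otimes w$, the image of $\pm w$ under Connes'
operator.
By (G1), $w\mapsto\langle w\rangle$ therefore induces an isomorphism from
$(\mathfrak n_\natural)_k$ to $\pi_{k+1}\widetilde A(X)$.

The cohomology of $S^{k+1}$ relative to a point lies in the top degree.
So, in the proof of Lemma~\ref{lem:thom}, we can take the flux of a Thom model
of this family to be $\vol\cdot z(w)$ with $z(w)\in\Lambda_k$.
The twisted cohomology of the fiber $(X\vee S^m,X)$ is free of rank one over
$\Lambda$, generated by $f$.
Pull (\ref{thom}) back to the disc $D^{k+1}$ and integrate over the disc.
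This shows that $z(w)$ is, up to sign, the endomorphism of the twisted
cohomology induced by $w$.
Hence $z$ is linear and multiplicative, up to signs and the convention for the
order of composition.
With that convention matched, $z$ is the identity on $\Gamma$.
The family clutched by $1+n_i$ is the suspended unit family restricted to the
$i$-th sphere, so $z(n_i)=\pm n_i$ by (\ref{unit}).
Therefore $z$ induces an automorphism of $\mathfrak n_\natural$.
Since $\reg\langle w\rangle$ is the class of $z(w)$, the result follows.
\end{proof}

\begin{corollary}\label{cor:three}
Let $X$ be a compact manifold homotopy equivalent to $S^3$, and $H_3$ a closed
$3$-form on $X$ that is not exact.
For every $p\ge2$ there is an $h$-cobordism bundle over $S^{2p}$, on $X\times
J^l$ for some $l$, such that
$$
\int_{S^{2p}}\Str\,(\delta L^{-1}H_3)^p\ne0.
$$
\end{corollary}

\begin{proof}
Up to a non-zero factor, this is the coefficient of $u^p$ in $\tau$ for the
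flux $uH_3$.
By Theorem~\ref{thm:trans} over $S^{2p}\times[0,1]$, it depends only on the
cohomology class of $H_3$.
Apply Lemma~\ref{lem:wedge} and Theorem~\ref{thm:cm}.
\end{proof}

\subsection{The general case}
We pass from wedges of spheres to arbitrary spaces by the fiberwise join
construction of Goodwillie's calculus.

\begin{proposition}\label{prop:cart}
If $X\to B\Gamma$ is $2$-connected, the regulator of the universal flux is an
equivalence $\widetilde A(X)\to\Sigma\widetilde\W(X)$.
\end{proposition}

\begin{proof}
Suppose first that $X$ is the double fiberwise suspension of a retractive
space over $B\Gamma$.
Then $\widetilde\W(X)\simeq\W(X)/\W(B\Gamma)$.
Collapse the contractible subcomplex $E\Gamma\subset\widetilde X$ to a
vertex $a$.
We may assume that the quotient has no other vertex and no non-degenerate
edge.
Its remaining simplices span a free $\QQ\Gamma$-module $U$ in positive degrees.
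The collapse induces a quasi-isomorphism from $\W(X)/\W(B\Gamma)$ to the
complex of cyclic words in $a$ and $U$ that contain a letter of $U$.
Indeed, in each length it comes from a quasi-isomorphism of bounded below
complexes of free $\QQ\Gamma$-modules.

Filter the latter complex by the number of letters of $U$.
By (U2), each gap between two such letters contributes to the associated graded
complex a factor with basis $1,a,a^2,\dots$, in which
$a^{2i-1}\mapsto\pm a^{2i}$ and $a^{2i}\mapsto0$.
Hence setting $a=0$ is a quasi-isomorphism, and
\begin{equation}\label{reduced}
\widetilde\W(X)\simeq\big(\text{cyclic words }\sigma_1\cdots\sigma_p\,g
\text{ with }\sigma_i\in U,\ p\ge1;\ \bar\partial\big).
\end{equation}
For $X=B\Gamma\vee\bigvee S^2$, the collapse and the substitution $a=0$ carry
the universal flux to that of Lemma~\ref{lem:wedge}.
So the proposition holds for such wedges.

A retractive space over $B\Gamma$ is the same, up to homotopy, as a pointed
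simplicial set on which $\Gamma$ acts freely away from the base point.
This is the realization of its pointed sets of simplices.
Its double suspension is therefore the realization of a simplicial object
whose terms are wedges $B\Gamma\vee\bigvee S^2$.
The right hand side of (\ref{reduced}) commutes with this realization, by the
Eilenberg-Zilber theorem and because only finitely many lengths occur in each
degree.
So does $\widetilde A$, by (G1), since loop spaces of connected spaces and
cyclic homology commute with realization.
This proves the proposition for double suspensions.

For general $X$ and a finite set $I$, let $X*I$ be the fiberwise join over
$B\Gamma$.
For a homotopy functor $F$, put
$$
T_NF(X)=\holim_{\emptyset\ne I\subset\{1,\dots,N\}}F(X*I).
$$
The cube $I\mapsto X*I$ is strongly cocartesian, and its maps are
$2$-connected.
We claim that $F(X)\simeq\holim_NT_NF(X)$ for $F=\widetilde A$ and
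$F=\widetilde\W$.
For $\widetilde A$ this is (G2).
For $\W/F^{p+1}$ it holds by Lemma~\ref{lem:words}, and it follows for $\W$ by
taking the limit over $p$.
So the proposition holds for $X$ if it holds for all $X*I$ with
$I\ne\emptyset$.

If $X$ is retractive, then $X*I$ is a fiberwise wedge of $|I|-1$ copies of the
fiberwise suspension of $X$.
We thus pass from double suspensions to suspensions, and from these to all
retractive spaces with $2$-connected retraction.
Finally, $X*I$ is retractive for every $X$ and every $I\ne\emptyset$.
\end{proof}

By (G1) and \cite{Go1}, it follows that $\widetilde\W(X)$ is the fiber of the
map of $S^1$-equivariant rational chains from the free loop space of $X$ to
that of $B\Gamma$.

Now let $X$ be a compact connected manifold and $\Gamma=\pi=\pi_1X$.
The linearization $A(B\pi)\to K(\ZA\pi)$ is a rational isomorphism on homotopy
groups of positive degree \cite{Wa0}.
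Dividing by the images of the units, we obtain
$$
\lin\colon\pi_k\HH(X)\otimes\QQ\to
\overline K_{k+1}(\pi)=(K_{k+1}(\ZA\pi)\otimes\QQ)/H_{k+1}(\pi;\QQ).
$$
Theorem~\ref{thm:cm} and Proposition~\ref{prop:cart} together yield

\begin{theorem}[completeness of the twisted torsion]\label{thm:main}
Let $X$ be a compact connected smooth manifold with fundamental group $\pi$,
and let $k\ge1$.
The analytic torsion of the universal flux is a homomorphism
$\tau\colon\pi_k\HH(X)\to\LL_k(X)$ with rational values, and there is an exact
sequence
\begin{multline*}
\overline K_{k+2}(\pi)\oplus\LL_{k+1}(X)\longrightarrow\LL_{k+1}(B\pi)
\longrightarrow\pi_k\HH(X)\otimes\QQ\\
\xrightarrow{(\lin,\,\tau)}\overline K_{k+1}(\pi)\oplus\LL_k(X)
\longrightarrow\LL_k(B\pi).
\end{multline*}
In particular:
\begin{itemize}
\item[(i)] $(\lin,\tau)$ is injective for $k\ge\cd\pi-1$ and bijective for
$k\ge\cd\pi$.
If $\pi$ is finite or free, it is bijective for all $k\ge1$.
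\item[(ii)] If $X\to B\pi$ has a homotopy section, then $(\lin,\tau)$ is
injective for all $k\ge1$.
\end{itemize}
\end{theorem}

\begin{proof}
By Proposition~\ref{prop:cart}, the square
$$
\begin{CD}
A(X)_\QQ @>\reg>> \Sigma\W(X)\\
@VVV @VVV\\
A(B\pi)_\QQ @>\reg>> \Sigma\W(B\pi)
\end{CD}
$$
is homotopy cartesian.
By (\ref{unit}) and (U1), the composite of the unit with the regulator
identifies the rational chains of a space with the summand of words of length
one with $g=1$.
So the square remains cartesian if we replace $A$ by the cofiber of the unit
and $\W$ by $\LL$.
By (\ref{wald}), the upper left corner then has $(k+1)$-st homotopy group
$\pi_k\HH(X)\otimes\QQ$.

The regulator of the universal flux on the manifold $X$ is, by naturality, the
extension to $\RE$ of the regulator on the nerve used in \S\ref{sect:univ}.
So Theorem~\ref{thm:cm} identifies the upper map with $\pm\tau$.
In particular, $\tau$ is additive and rational.
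The exact sequence is the Mayer-Vietoris sequence of the square.
Part (i) follows from Lemma~\ref{lem:words}.
In (ii), the section makes $\LL_{k+1}(X)\to\LL_{k+1}(B\pi)$ surjective.
\end{proof}

We give two examples, in both of which (\ref{reduced}) computes the target.
Let $X$ be homotopy equivalent to a wedge of $q$ copies of $S^3$.
The universal flux reduces to $\sum_iu_iH_i$, where the $H_i$ are closed
$3$-forms and the $u_i$ are non-commuting variables.
For $p\ge2$, the space $\LL_{2p}(X)$ has a basis of cyclic words of length $p$
in the $u_i$.
It has dimension $\frac1p\sum_{d|p}\varphi(d)q^{p/d}$, where $\varphi$ is
Euler's function.
The corresponding forms $\Str(KH_{i_1}\cdots KH_{i_p})$ give linearly
independent invariants of $\pi_{2p}\HH(X)$.
By Theorem~\ref{thm:main}, their common kernel in $\pi_{2p}\HH(X)\otimes\QQ$
is isomorphic to $K_{2p+1}(\ZA)\otimes\QQ$.

Next, let $X$ be homotopy equivalent to $B\pi\vee S^2$.
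The kernel of $\lin$ on $\pi_1\HH(X)\otimes\QQ$ is then identified by $\tau$
with the span of the words $n\,g$, $g\ne1$.
This is the rationalization of the group in which the second pseudoisotopy
obstruction of Hatcher and Wagoner \cite{HW} lies.
Here only the first term $\Str(KH)$ of (\ref{def}) contributes.
It is the integral, against the flux, of the kernel of $K$ between a point of
the universal covering and its translates.

\end{document}
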